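\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\G}{\mathcal{G}}
\newcommand{\hG}{\widehat{\mathcal{G}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bW}{\overline{\mathcal{W}}}
\newcommand{\hh}{\mathbf{h}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Local rigidity via holonomy]{Local Rigidity of Higher Rank Homogeneous Abelian Actions: a Short Proof via Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

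\begin{abstract}
We give a short proof of the theorem of Vinhage and Wang on $C^1$-small perturbations of genuinely higher rank translation actions of $\R^k\times\Z^l$. One argument treats the symmetric and the twisted symmetric space examples. It needs no presentation of the ambient group, no cocycle theory and no normal forms. It produces a $C^\infty$ conjugacy in every case, including actions with Jordan blocks and symplectic twisted spaces with a zero weight.
\end{abstract}

\maketitle

\section{Introduction}

An action on a compact manifold is locally rigid if every nearby action can be brought, by a change of coordinates, into a prescribed family of models. For a single Anosov diffeomorphism the change of coordinates exists but is rarely differentiable. For a single partially hyperbolic one it need not exist. Commuting maps behave differently. When $\R^k\times\Z^l$ acts by translations on a compact homogeneous space $\G/\Lambda$, and no rank one system is hidden in the action, one expects each perturbation to be smoothly conjugate to another action by translations.

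Vinhage and Wang \cite{VW} proved a theorem of this kind for genuinely higher rank actions, where $\G$ is a semisimple group or its semidirect product with a representation. The perturbation is only required to be $C^1$-small. They obtain a H\"older conjugacy unless the representation has both an invariant alternating form and a zero weight. They obtain a smooth one if no root or weight vanishes on the acting group.

Most of their proof is algebraic. It shows that the group presented by the coarse Lyapunov subgroups and their commutator relations is a central extension of $\G$. For this they rebuild the root subgroups which the action does not see, compare the result with Deodhar's presentation of the universal central extension \cite{De}, and treat the weight spaces of the representation by further computations.

We give a proof which has no cases, and which removes both restrictions. The precise statement is Theorem \ref{thm:main}.

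\begin{theorem}
Every genuinely higher rank translation action on a symmetric or twisted symmetric space example is $C^{\infty,1,\infty}$ locally rigid.
\end{theorem}

The root computations are replaced by one identity. Take a line in the space of Lyapunov exponents, and let $\mf w$ be the sum of the Lyapunov subspaces of $\mf g=\Lie(\G)$ whose exponents are off that line. Then
\[ \mf g=\mf w+[\mf w,\mf w], \]
because the right side is an ideal with a rank one quotient. This identity gives the central extension theorem in under a page. It also gives smoothness: the translations of a coarse Lyapunov leaf turn out to be compositions of holonomies which are smooth for general reasons.

\subsection{Outline of the Paper}
Sections \ref{sec:setting} and \ref{sec:statement} describe the actions and state the theorem. Section \ref{sec:history} discusses earlier work and the sources of our arguments. Section \ref{sec:geom1} collects the facts we need about $\G$ and its universal central extension $\hG$. The proof then has four steps.
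\begin{enumerate}
\item[(i)] The perturbed neutral leaves form a bundle $P$ over $\G/\Lambda$. Each stable subgroup of $\G$ acts on $P$ by holonomy along perturbed stable leaves (Section \ref{sec:geom2}).
\item[(ii)] Compatible actions of the stable subgroups on any manifold extend to an action of $\hG$ (Section \ref{sec:alg}).
\item[(iii)] The action of $\hG$ on $P$ has an invariant section (Section \ref{sec:lattice}).
\item[(iv)] This section defines a smooth conjugacy (Section \ref{sec:proof}).
\end{enumerate}

\section{The setting}\label{sec:setting}

\subsection{Symmetric and twisted symmetric space examples}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors, and let $\Gamma$ be a cocompact lattice in $G$. The pair $(\G,\Lambda)$ is one of the following.
\begin{enumerate}
\item[(a)] \emph{Symmetric space examples:} $\G=G$ and $\Lambda=\Gamma$.
\item[(b)] \emph{Twisted symmetric space examples:} $\G=G\ltimes_\rho\R^d$ and $\Lambda=\Gamma\ltimes_\rho\Z^d$. Here $\rho:G\to SL(d,\R)$ has no trivial summand and $\rho(\Gamma)\subset SL(d,\Z)$.
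\end{enumerate}
In both cases $M=\G/\Lambda$ is compact and $\mf g=\Lie(\G)$ is perfect. Put $A=\R^k\times\Z^l$. A continuous homomorphism $i:A\to\G$ defines the \emph{translation action} $\alpha_i(a)(z\Lambda)=i(a)z\Lambda$. We fix one such homomorphism $i_0$.

\subsection{Exponents and the neutral group}
The operators $\Ad i_0(a)$ commute, so
\[ \mf g=\bigoplus_\chi\mf g_\chi ,\qquad [\mf g_\chi,\mf g_\mu]\subset\mf g_{\chi+\mu}. \]
Here $\chi$ runs over finitely many linear functionals on $\R^{k+l}\supset A$, the \emph{exponents}, and the eigenvalues of $\Ad i_0(a)$ on $\mf g_\chi$ have modulus $e^{\chi(a)}$. Jordan blocks are allowed. Ideals and quotients of $\mf g$ inherit this decomposition.

The \emph{neutral group} is
\[ N=\{g\in\G:\ \Ad(g)\mf g_\chi=\mf g_\chi\text{ for all }\chi\}. \]
It is the centralizer of the hyperbolic part of $i_0(A)$, as in \cite{VW}. It is closed and contains $i_0(A)$. Its Lie algebra is $\mf n=\mf g_0$. Indeed, an element of $\mf g_\mu$, $\mu\ne0$, whose adjoint action preserves every $\mf g_\chi$ is central, and central elements have exponent $0$.

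\section{Statement of Main Results}\label{sec:statement}

\begin{definition}
The action $\alpha_{i_0}$ is \emph{genuinely higher rank} if
\begin{center}
$(*)$\quad every nonzero quotient of the Lie algebra $\mf g$\\ carries two linearly independent exponents.
\end{center}
\end{definition}

The hypothesis in \cite{VW} is that the lifted action on $\G$ has no rank one factor. This implies $(*)$. If $(*)$ fails, then it fails for a simple quotient of $\mf g$, and the translation action on the adjoint group of that quotient is a rank one factor.

\begin{theorem}\label{thm:main}
Let $\alpha_{i_0}$ be genuinely higher rank, and let $\mathbb A$ be a compact generating set of $A$. Let $\alpha$ be a $C^\infty$ action of $A$ on $M$ which is sufficiently $C^1$-close to $\alpha_{i_0}$ on $\mathbb A$. Then there are a $C^\infty$ diffeomorphism $h$ of $M$ and a continuous homomorphism $i:A\to N$ such that
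\[ \alpha(a)\circ h=h\circ\alpha_i(a)\qquad\text{for all }a\in A. \]
As $\alpha\to\alpha_{i_0}$, the map $h$ tends uniformly to the identity and $i$ tends to $i_0$ uniformly on $\mathbb A$.
\end{theorem}

\begin{remark}
This is $C^{\infty,1,\infty}$ local rigidity in the terminology of \cite{VW}. It contains all the H\"older and smooth assertions of \cite[Theorem 3.1]{VW}. The conclusion appears to be new for actions with Jordan blocks, where smoothness was left open there, and for symplectic twisted spaces with a zero weight, which that theorem excludes.
\end{remark}

\section{History of the rigidity problem}\label{sec:history}

\subsection{Previous rigidity theorems}
Katok and Spatzier \cite{KS97} proved local rigidity for higher rank algebraic Anosov actions. Damjanovi\'c and Katok \cite{DK} introduced the geometric method, which builds the conjugacy along paths made of stable legs. They applied it to generic restrictions of Weyl chamber flows for the special linear groups. Vinhage \cite{V} treated generic restrictions in general semisimple groups, and \cite{VW} removed the genericity assumption and added the twisted spaces.

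The scheme of \cite{VW} is also the basis of recent work on centralizer rigidity by Z.~W.~Wang \cite{ZWW1,ZWW2} and by Wang and Wilkinson \cite{WW}, which concerns diagonalizable models. By a KAM method, Z.~J.~Wang \cite{ZJW} obtains smooth rigidity for a wider class of actions, for perturbations that are small in $C^{\ell}$ with $\ell$ large.

\subsection{Sources of the present argument}
Following perturbed stable leaves over a path of the model is the canonical projection of \cite{DK}. Global holonomy between neutral leaves also appears in \cite{ZWW1}.

The statement of Theorem \ref{thm:central} is due to Vinhage and Wang. So is the use, in this setting, of the fact that a relation between two opposite coarse Lyapunov subgroups is central \cite[\S9]{VW}. Ordering the exponents around a circle and exchanging stable and unstable legs one ray at a time is a device of Spatzier and Vinhage \cite{SV}; see also \cite{DSVX}. Combining centrality with the Gleason--Palais theorem is Vinhage's idea \cite{V}. The rescaling in Section \ref{sec:lattice} is that of Thurston's stability theorem \cite{Th}.

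Deducing smoothness from a transitive group of diffeomorphisms of a leaf, followed by subelliptic regularity, goes back to \cite{KS97}. Fisher, Kalinin and Spatzier \cite{FKS} obtained such a group from smooth holonomies, using normal forms to pass to limits. Here no limits are needed.

We use no result of \cite{VW}. We also do without Deodhar's theorem, the topology of free products, twisted cocycles and their periodic cycle functionals, H\"older estimates for the leaf conjugacy, superrigidity, and normal forms. The general theorems that we do quote are stated where they are used.

\section{Geometric Preparatory step I: Lyapunov subgroups and central extensions}\label{sec:geom1}

\subsection{A circular order on the exponents}
Choose $a_1,a_2\in A$ so that the map $\chi\mapsto(\chi(a_1),\chi(a_2))$ sends each linearly independent pair of exponents to an independent pair in $\R^2$. This is possible because $A$ is Zariski dense in $\R^{k+l}$. By $(*)$, nonzero exponents have nonzero images. From now on we picture the exponents in this plane.

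The nonzero exponents span $m\ge2$ lines. Number the $2m$ half-lines counterclockwise as $R_j$, $j\in\Z/2m\Z$, so that $R_{j+m}=-R_j$. Define subalgebras
\[ \mf u_j=\sum_{\chi\in R_j,\ \chi\neq0}\mf g_\chi,\qquad
\mf w_j=\mf u_{j+1}+\dots+\mf u_{j+m-1},\qquad
\mf v_j=\mf u_j+\mf w_j . \]
Some $\mf u_j$ may be zero. The algebras $\mf w_j$ and $\mf w_{j+m}$ correspond to the two open half-planes bounded by $R_j\cup R_{j+m}$. Let $U_j$, $W_j$, $V_j$ be the corresponding connected subgroups of $\G$. All of them are normalized by $N$.

Call $b\in A$ \emph{regular} if no nonzero exponent vanishes at $b$. Its \emph{stable subgroup} $V_b$ has Lie algebra $\mf v_b=\sum_{\chi(b)<0}\mf g_\chi$. This algebra is nilpotent, $\exp:\mf v_b\to V_b$ is bijective, and
\begin{equation}\label{eq:NV}
N\cap V_b=\{e\}.
\end{equation}
Indeed, $\exp X$ determines $X$ and lies outside $N$ for small nonzero $X\in\mf v_b$, and conjugation by $i_0(b)$ contracts $\mf v_b$ and preserves $N$. Each $V_j$ is a stable subgroup, and
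\begin{equation}\label{eq:four}
\begin{aligned}
V_j&=U_j\ltimes W_j, & V_{j+m+1}&=U_j\ltimes W_{j+m},\\
V_{j+1}&=U_{j+m}\ltimes W_j, & V_{j+m}&=U_{j+m}\ltimes W_{j+m}.
\end{aligned}
\end{equation}

For each $j$ and each $W\in\{W_j,W_{j+m}\}$, choose a regular $b$ such that
\begin{equation}\label{eq:fast}
V_b=U_jW,\qquad \mu(b)<\chi(b)\ \text{ for all exponents $\mu$ of $W$ and $\chi$ of $U_j$}.
\end{equation}
It suffices to take an integer combination of $a_1,a_2$ whose direction is close to the annihilator of $R_j$, on the appropriate side. Let $B$ be the finite set of chosen elements. The groups $V_b$, $b\in B$, are exactly the groups $V_j$.

\begin{lemma}\label{lem:gen}
For each $j$, the subspaces $\mf w_j$ and $\mf w_{j+m}$ generate the Lie algebra $\mf g$. Each of $\mf u_j$ and $\mf u_{j+m}$ is spanned by brackets $[X,Y]$, where $X,Y\in\mf w_j\cup\mf w_{j+m}$ lie in a common $\mf v_i$.
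\end{lemma}

\begin{proof}
Put $\mf w=\mf w_j+\mf w_{j+m}$ and $\mf l=\mf u_{j+m}+\mf n+\mf u_j$. Then $\mf g=\mf l\oplus\mf w$ and $[\mf l,\mf w]\subset\mf w$. Hence $\mf I=\mf w+[\mf w,\mf w]$ is stable under $\mf l$, and $[\mf w,\mf I]\subset[\mf w,\mf l+\mf w]\subset\mf I$. So $\mf I$ is an ideal. The exponents of $\mf g/\mf I$ lie on one line, so $\mf I=\mf g$ by $(*)$.

If $\chi$ is a nonzero exponent on this line, it follows that $\mf g_\chi$ is the sum of the spaces $[\mf g_\mu,\mf g_\nu]$ with $\mu+\nu=\chi$ and $\mu,\nu$ off the line. Such $\mu$ and $\nu$ are not proportional, so $\mf g_\mu$ and $\mf g_\nu$ lie in a common $\mf v_i$.
\end{proof}

\begin{lemma}\label{lem:words}
Let a connected Lie group be generated by finitely many connected Lie subgroups. Near any point, one can write $g=g_1\cdots g_r$ with $r$ fixed, where each factor lies in a fixed one of the subgroups and depends continuously on $g$.
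\end{lemma}

\begin{proof}
The images of the countably many multiplication maps cover the group. By Sard's theorem one of these maps is a submersion somewhere, so it has a local section. Multiplying by a fixed word moves this section to any given point.
\end{proof}

\subsection{The universal central extension}
Since $\mf g$ is perfect, it has a universal central extension $\hat{\mf g}\to\mf g$. The algebra $\hat{\mf g}$ is finite dimensional and perfect, and every central extension of it splits \cite[\S7.9]{We}. We never need to compute it. Let $\hG$ be the simply connected group with Lie algebra $\hat{\mf g}$, and put
\[ \pi:\hG\to\G,\qquad \mf z=\ker d\pi,\qquad \hat{\mf n}=d\pi^{-1}(\mf n),\qquad \Delta=\pi^{-1}(\Lambda). \]
Thus $M=\hG/\Delta$. The closed subgroup $\Delta$ is cocompact, hence compactly generated. It is discrete only if $\mf z=0$.

An element of $\ker\pi$ acts trivially on brackets, hence on $\hat{\mf g}$. So $\Ad i_0(A)$ acts on $\hat{\mf g}$. In the resulting decomposition the exponent $0$ corresponds to $\hat{\mf n}$, and $d\pi$ is an isomorphism on the other summands. Therefore $U_j$, $W_j$ and $V_j$ lift isomorphically to $\hG$, and we use the same names for the lifts.

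The lifted groups $V_j$ generate $\hG$. Indeed, the subalgebra generated by their Lie algebras maps onto $\mf g$ by Lemma \ref{lem:gen}, so it contains $[\hat{\mf g},\hat{\mf g}]=\hat{\mf g}$.

\begin{lemma}\label{lem:T}
Every continuous homomorphism $\Delta\to\R$ is zero.
\end{lemma}

\begin{proof}
We use four standard facts about property (T), for $\sigma$-compact locally compact groups \cite[3.5.4, 2.12.4, 1.7.1, 1.3.6]{BHV}. It holds for connected semisimple Lie groups whose simple factors have real rank at least two. It is equivalent to the existence of a fixed point for every continuous affine isometric action on a Hilbert space. It passes to closed subgroups of finite covolume. It forces the abelianization to be compact. So it suffices to show that $\hG$ has the fixed point property.

Let $L$ be a Levi subgroup of $\hG$. By $(*)$ its simple factors have real rank at least two. So in any such action of $\hG$, the group $L$ fixes a point $x$. Take a regular element $g$ of a split Cartan subgroup of $L$. If $g^tug^{-t}\to e$ as $t\to\infty$ or as $t\to-\infty$, then
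\[ \|ux-x\|=\|g^tug^{-t}x-x\|\to0, \]
so $u$ fixes $x$. The stable and unstable subalgebras of $\Ad g$ generate an ideal containing $\Lie(L)$. The quotient by this ideal is solvable and perfect, hence zero. So $\hG$ fixes $x$.
\end{proof}

\section{Geometric Preparatory step II: holonomy between neutral leaves}\label{sec:geom2}

\subsection{Conventions}
From now on $\alpha$ runs through a sequence of perturbations converging to $\alpha_{i_0}$ in $C^1$, uniformly on $\mathbb A$. It is enough to prove Theorem \ref{thm:main} for all but finitely many terms. We usually omit the index, and we discard finitely many terms whenever convenient. The convergence holds on every compact subset of $A$, so we may assume $B\subset\mathbb A$.

Fix a right invariant Riemannian metric on $\G$, and trivialize $T\G$ by right translations. Lift $\alpha$ to an action $a\mapsto f_a$ on $\G$ which commutes with the right action of $\Lambda$ and converges to left translation by $i_0(a)$. To do so, lift the flows, and lift each generator of $\Z^l$ to the map nearest its translation. These lifts commute, because a deck transformation close to the identity is trivial.

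\subsection{The leaf conjugacy and the stable foliations}
Fix $b_0\in B$. Translation by $i_0(b_0)$ is normally hyperbolic to the foliation of $M$ by orbits of the identity component of $N$. This foliation is smooth, hence plaque expansive. Fix also $\lambda<1$ with $e^{\chi(b)}<\lambda$ whenever $b\in B$ and $\chi(b)<0$. We quote two results of Hirsch, Pugh and Shub \cite[\S\S5--7]{HPS}, lifted to $\G$; see also \cite{PSW}.

\smallskip
\noindent\textbf{(H1)} There is a homeomorphism $\hh$ of $\G$, commuting with $\Lambda$, such that $\hh^{-1}f_{b_0}\hh(x)\in Nx$ for all $x$. It is $C^1$ along the cosets $Nx$. As $\alpha\to\alpha_{i_0}$ it converges uniformly to the identity, together with its derivative along these cosets.

\smallskip
\noindent\textbf{(H2)} For $b\in B$, the map $f_b$ has a continuous stable foliation $\W_b$ with uniformly $C^\infty$ leaves, characterized by
\[ y'\in\W_b(y)\iff d(f_b^ty,f_b^ty')=O(\lambda^t)\quad\text{as }t\to\infty. \]
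The \emph{local leaves}, closed discs of a small fixed radius, are contracted at this rate, with constants independent of $\alpha$. As $\alpha\to\alpha_{i_0}$ they converge uniformly in $C^1$ to discs in the cosets $V_by$.

\smallskip
By this characterization, every $f_a$ preserves every $\W_b$. Put
\[ \bar f_a=\hh^{-1}f_a\hh,\qquad \bW_b=\hh^{-1}(\W_b). \]
There is a constant $C$ with the following property. If $x'$ is in the local $\bW_b$-leaf of $x$, and $x''\in Nx'$ is close to $x'$, then
\begin{equation}\label{eq:transv}
d(\hh x,\hh x')\le C\,d(\hh x,\hh x'').
\end{equation}
Indeed, in an exponential chart the chord from $\hh x$ to $\hh x'$ is almost parallel to $\mf v_b$, and the chord from $\hh x'$ to $\hh x''$ is almost parallel to $\mf n$.

A point $x'$ near $x$ can be written uniquely as $x'=n\exp(\xi)x$, with $n\in N$ near $e$ and with $\xi=\xi(x,x')\in\sum_{\chi\ne0}\mf g_\chi$ small.

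\begin{lemma}\label{lem:chains}
There is $\delta>0$ with the following property. Let $b\in B$. Let $(x_t)$ and $(x_t')$ be sequences with $d(x_t,x_t')\le\delta$, whose steps $x_{t+1}x_t^{-1}$ and $x'_{t+1}x_t'^{-1}$ lie in $N$ and within $\delta$ of $i_0(b)$. If this holds for all $t\ge0$, then $\xi(x_0,x_0')\in\mf v_b$. If it holds for all $t\in\Z$, then $x_0'\in Nx_0$.
\end{lemma}

\begin{proof}
Let $c,c'$ be the steps at time $t$, and write $x_t'=n\exp(\xi)x_t$. Then
\[ x_{t+1}'=(c'nc^{-1})\exp(\Ad(c)\xi)\,x_{t+1}, \]
so $\xi(x_{t+1},x_{t+1}')=\Ad(c)\,\xi(x_t,x_t')$. The operator $\Ad(c)$ preserves each $\mf g_\chi$. In a norm adapted to $i_0(b)$, it uniformly expands $\mf g_\chi$ if $\chi(b)>0$ and uniformly contracts it if $\chi(b)<0$. Since $\xi(x_t,x_t')$ stays bounded, both claims follow.
\end{proof}

For $a\in\mathbb A$, apply the lemma with $b=b_0$ to the sequences
\[ x_t=i_0(a)\bar f_{b_0}^t(x),\qquad x_t'=\bar f_a\bar f_{b_0}^t(x)=\bar f_{b_0}^t\bar f_a(x). \]
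It gives $\bar f_a(x)\in Nx$. Since $\mathbb A$ generates $A$,
\begin{equation}\label{eq:cosets}
\bar f_a(Nx)=Nx\qquad\text{for all }a\in A,\ x\in\G.
\end{equation}

\begin{proposition}\label{prop:hol}
For $b\in B$, $x\in\G$ and $v\in V_b$, the leaf $\bW_b(x)$ meets $Nvx$ in exactly one point $\Phi_b(v,x)$. Moreover:
\begin{enumerate}
\item $\Phi_b$ is continuous, and $v\mapsto\Phi_b(v,x)$ is a homeomorphism of $V_b$ onto the leaf $\bW_b(x)$;
\item as $\alpha\to\alpha_{i_0}$, $\Phi_b(v,x)\to vx$ uniformly for $x\in\G$ and $v$ in a compact set;
\item $\Phi_b(v,x)=\Phi_{b'}(v,x)$ for $b'\in B$ and $v\in V_b\cap V_{b'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\bar f=\bar f_b$. By \eqref{eq:cosets}, $\bar f^tx=c_tx$, where $c_t$ is a product of $t$ elements of $N$ close to $i_0(b)$. Put $v_t=c_tvc_t^{-1}$. Then $Nvx=Nv_t\bar f^tx$. Also $v_t\to e$ as $t\to\infty$, uniformly in $x$, in $\alpha$, and in $v$ from a compact set.

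\emph{Existence.} By Lemma \ref{lem:chains}, $x'\mapsto\xi(x,x')$ maps the local leaf of $x$ into $\mf v_b$. As $\alpha\to\alpha_{i_0}$, this map converges uniformly to the logarithmic chart of a disc in $V_bx$. By Brouwer's theorem its image contains a fixed ball about $0$. So the local leaf lies in $NV_bx$, and it meets $Nvx$ for all $v$ in a fixed neighborhood $O$ of $e$. Apply this at $\bar f^tx$ for large $t$, and pull back using \eqref{eq:cosets}. We find that $\bW_b(x)$ lies in $NV_bx$ and meets $Nvx$ for every $v\in V_b$.

\emph{Uniqueness.} Suppose two points of one leaf lie in one coset of $N$. After iteration they are close and lie in one local leaf. Then \eqref{eq:transv}, with $x''=x$, shows that they coincide. In particular
\begin{equation}\label{eq:scale}
\Phi_b(v,x)=\bar f^{-t}\,\Phi_b(v_t,\bar f^tx).
\end{equation}

\emph{Proof of (1) and (2).} For $v\in O$, the point $\Phi_b(v,x)$ is the only intersection of a compact local leaf with a closed coset, and both vary continuously. So it is continuous in $(v,x)$. Likewise, any limit of it as $\alpha\to\alpha_{i_0}$ lies in $V_bx\cap Nvx=\{vx\}$. This convergence is uniform in $x$ because $M$ is compact. Formula \eqref{eq:scale} extends both statements to all $v$. By \eqref{eq:NV}, the map $v\mapsto\Phi_b(v,x)$ is a continuous bijection onto the leaf. It is a homeomorphism by invariance of domain.

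\emph{Proof of (3).} Let $x_1=\Phi_b(v,x)$ and $x_2=\Phi_{b'}(v,x)$. The map $\bar f$ preserves $\bW_{b'}$ and each coset, so $\bar f^tx_2=\Phi_{b'}(v_t,\bar f^tx)$. For large $t$ this point lies in the local $\bW_{b'}$-leaf of $\bar f^tx$. It is also close to $\bar f^tx_1$ and in the same coset. By \eqref{eq:transv},
\[ d(f_b^t\hh x,f_b^t\hh x_2)\le C\,d(f_b^t\hh x,f_b^t\hh x_1)=O(\lambda^t). \]
Thus $x_2\in\bW_b(x)$, and $x_2=x_1$ by uniqueness.
\end{proof}

\subsection{The bundle of neutral leaves}
Think of $(z,n)\in\G\times N$ as the pair of points $z$ and $nz$ in one coset. An element $v\in V_b$ translates the first point and slides the second along its stable leaf:
\begin{equation}\label{eq:action}
v(z,n)=(vz,n'),\qquad\text{where}\quad \{n'vz\}=\bW_b(nz)\cap Nvz .
\end{equation}
That is, $n'vz=\Phi_b(nvn^{-1},nz)$. This is an action of $V_b$, since lying on the same leaf is an equivalence relation. It commutes with $\Lambda$, so it descends to
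\[ P=M\times N. \]
By Proposition \ref{prop:hol}, these actions are continuous and agree on the groups $U_i$. As $\alpha\to\alpha_{i_0}$ they converge, uniformly on compact sets, to $v(z,n)=(vz,n)$.

The group $N$ also acts on $P$, by $\sigma_c(z,n)=(cz,nc^{-1})$. This moves the first point of the pair and keeps the second. Directly from \eqref{eq:action}, we have the following identity of maps of $P$:
\begin{equation}\label{eq:sigma}
\sigma_c\circ v\circ\sigma_c^{-1}=cvc^{-1}\qquad(c\in N,\ v\in V_b).
\end{equation}

\section{Algebraic Preparatory step: the main technical step}\label{sec:alg}

This section involves no dynamics. Let $S$ be the free product of the groups $V_j$, with the copies of each $U_i$ identified. Write $\tilde v$ for the image of $v\in V_j$ in $S$. The two copies of $W_j$, in $V_j$ and in $V_{j+1}$, have the same image, because $W_j$ is generated by the $U_i$ it contains. The inclusions $V_j\subset\hG$ define a surjective homomorphism $q:S\to\hG$.

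\begin{theorem}\label{thm:central}
The group $S$ is perfect, and $\ker q$ is central in $S$.
\end{theorem}

\begin{theorem}\label{thm:extend}
Suppose each $V_j$ acts continuously on a manifold $X$, and the actions agree on the groups $U_i$. Then they extend to a continuous action of $\hG$ on $X$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:central}}
We first show that, for each $j$,
\begin{equation}\label{eq:Sgen}
\widetilde W_j\text{ and }\widetilde W_{j+m}\text{ generate }S.
\end{equation}
Let $X,Y\in\mf v_i$ be as in Lemma \ref{lem:gen}. In the Lie group $V_i$, the subgroup generated by $\exp\R X$ and $\exp\R Y$ is a connected Lie subgroup, and its commutator subgroup contains $\exp\R[X,Y]$. These last one-parameter groups generate $U_j$ and $U_{j+m}$. Since $V_i$ maps homomorphically to $S$, this proves \eqref{eq:Sgen}. It also shows that every $\widetilde U_j$ lies in $[S,S]$, so $S$ is perfect.

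For $v\in V_j$, let $\theta(v)\in\Aut(S)$ be conjugation by $\tilde v$. For $n\in N$, let $\theta(n)$ be the automorphism $\tilde v\mapsto\widetilde{nvn^{-1}}$. Then $\theta$ is a homomorphism on $N$ and on each $V_j$, and $\theta(n)\theta(v)\theta(n)^{-1}=\theta(nvn^{-1})$. We will extend $\theta$ to all of $\hG$.

\smallskip
\emph{Step 1: opposite rays.} Let $u^+,u_1^+\in U_j$, let $u^-,u_1^-\in U_{j+m}$, and let $n,n_1\in N$. We claim that
\begin{equation}\label{eq:rankone}
u^-nu^+=u_1^+n_1u_1^-\ \Longrightarrow\ \theta(u^-)\theta(n)\theta(u^+)=\theta(u_1^+)\theta(n_1)\theta(u_1^-).
\end{equation}
By \eqref{eq:four}, each of the six automorphisms preserves $\widetilde W_j$ and $\widetilde W_{j+m}$, and acts there by the corresponding conjugation in $\G$. So the two products agree on these subgroups. By \eqref{eq:Sgen} they agree on $S$.

\smallskip
\emph{Step 2: turning the half-plane.} Since $\mf g=\mf v_{j+m}\oplus\mf n\oplus\mf v_j$, each $g\in\G$ near $e$ is uniquely a product $v^-nv^+$ of elements of $V_{j+m}$, $N$ and $V_j$ near $e$. Define
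\[ \Theta_j(g)=\theta(v^-)\theta(n)\theta(v^+). \]
Write $v^-=w^-u^-$ and $v^+=u^+w^+$, with $w^-\in W_{j+m}$, $u^-\in U_{j+m}$, $u^+\in U_j$ and $w^+\in W_j$. The element $u^-nu^+$ is near $e$ in the subgroup with Lie algebra $\mf u_{j+m}\oplus\mf n\oplus\mf u_j$. So it can also be written as $u_1^+n_1u_1^-$, with factors near $e$. Then
\[ g=(w^-u_1^+)\,n_1\,(u_1^-w^+), \]
and by \eqref{eq:four} this is the decomposition which defines $\Theta_{j+1}(g)$. By \eqref{eq:rankone}, $\Theta_{j+1}(g)=\Theta_j(g)$. Hence all the $\Theta_j$ coincide near $e$ with a single map $\Theta$.

\smallskip
\emph{Step 3: multiplicativity.} Let $g$ be near $e$. For $v\in V_j$ near $e$ we have $\Theta(vg)=\theta(v)\Theta(g)$. To see this, compute with $\Theta_{j+m}$, whose first factor lies in $V_j$. For $n\in N$ near $e$ we have $\Theta(ng)=\theta(n)\Theta(g)$, because $N$ normalizes each $V_j$. Applying these rules to the three factors of an element $g'$ near $e$ gives $\Theta(g'g)=\Theta(g')\Theta(g)$.

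A local homomorphism from a simply connected Lie group to an abstract group extends to a homomorphism \cite[Chapter II, \S VII]{Ch}. So $\Theta\circ\pi$ extends to $\widehat\Theta:\hG\to\Aut(S)$. The automorphism $\widehat\Theta(q(s))$ is conjugation by $s$ when $s=\tilde v$ with $v\in V_j$ near $e$. These elements generate $S$, so the same holds for all $s\in S$. Therefore $\ker q$ is central. \qed

\subsection{Proof of Theorem \ref{thm:extend}}
We quote the following from Gleason and Palais \cite[\S\S3--4 and Corollary 7.4]{GP}. In a Hausdorff topological group, the arc components of open sets form a base for a finer group topology. This topology is locally arcwise connected, and continuous maps from manifolds into the group remain continuous. A locally arcwise connected group which injects continuously into a finite dimensional metric space is a Lie group.

The given actions define an action of $S$ on $X$. Fix $x\in X$; we show that $\ker q$ fixes $x$. Let $S$ act diagonally on $X\times\hG$, by left translation through $q$ on the second factor. Give its image in the homeomorphism group of this manifold the compact-open topology, which is a Hausdorff group topology \cite{Ar}. The stabilizer of $(x,e)$ is closed and lies in the image of $\ker q$. It is therefore normal, by Theorem \ref{thm:central}.

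Let $L$ be the quotient by this stabilizer. The orbit map injects $L$ continuously into $X\times\hG$, so $L$ is a Lie group in the finer topology. It is connected, since it is generated by continuous images of the $V_j$. By Theorem \ref{thm:central} it is perfect, and the continuous surjection $L\to\hG$ has central kernel.

So $\Lie(L)$ is a perfect central extension of $\hat{\mf g}$. This extension splits, so $\Lie(L)=\hat{\mf g}$. Thus $L\to\hG$ is a covering, and hence an isomorphism. This means that $\ker q$ fixes $x$. The action of $S$ therefore descends to $\hG$, and it is continuous by Lemma \ref{lem:words}. \qed

\section{Trivialization of the lattice monodromy}\label{sec:lattice}

By Theorem \ref{thm:extend}, the actions \eqref{eq:action} extend to an action of $\hG$ on $P$ which covers its action on $M$. By Lemma \ref{lem:words}, this action converges, uniformly on compact sets, to $g(z,n)=(gz,n)$ as $\alpha\to\alpha_{i_0}$. Let $o=e\Lambda$ and $p=(o,e)$. The group $\Delta$ preserves the fiber $\{o\}\times N$.

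\begin{proposition}\label{prop:fixed}
For all sufficiently small perturbations, $\Delta$ fixes $p$.
\end{proposition}

\begin{proof}
We now index the perturbations by $s$.

\smallskip
\emph{Step 1: a commuting action on the fibers.} Let $\widehat N\subset\hG$ be the connected subgroup with Lie algebra $\hat{\mf n}$. For $\nu\in\widehat N$ and $x\in P$ put
\[ x\cdot\nu=\nu\,\sigma_{\pi(\nu)}^{-1}(x). \]
By \eqref{eq:sigma}, conjugation by $\sigma_{\pi(\nu)}$ and conjugation by $\nu$ have the same effect on the action of each $V_j$, hence on that of $\hG$. So $x\mapsto x\cdot\nu$ commutes with $\hG$. Consequently
\[ (x\cdot\nu)\cdot\nu'=\nu\big((\sigma_{\pi(\nu)}^{-1}x)\cdot\nu'\big)=x\cdot(\nu\nu'). \]
This right action preserves each fiber of $P\to M$. As $s\to\infty$ it converges, uniformly on compact sets, to $(z,n)\cdot\nu=(z,n\pi(\nu))$.

Choose a linear complement $\mf n'$ to $\mf z$ in $\hat{\mf n}$. Near $0\in\mf n'$, the maps $\xi\mapsto p\cdot\exp\xi$ converge uniformly to a chart of the fiber at $p$. Also $\gamma p\to p$, uniformly for $\gamma$ in a compact subset of $\Delta$. By Brouwer's theorem, for such $\gamma$ and large $s$ we can solve
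\[ \gamma p=p\cdot\exp\xi_s(\gamma),\qquad \xi_s(\gamma)\in\mf n' . \]
We take a solution of least norm. Then $\xi_s\to0$ uniformly on compact sets.

\smallskip
\emph{Step 2: $\xi_s$ is almost additive.} Suppose that $\eta_s\to0$ in $\hat{\mf n}$ and that $p\cdot\exp\eta_s=p$ for the $s$-th action. We claim that $d\pi(\eta_s)=o(|\eta_s|)$. If not, a subsequence of $\eta_s/|\eta_s|$ converges to some $X$ with $d\pi(X)\ne0$. For each real $r$, suitable powers of $\exp\eta_s$ converge to $\exp rX$, and they fix $p$. In the limit we get $\exp(r\,d\pi(X))=e$ for all $r$, a contradiction.

Now let $\gamma_s,\gamma_s'$ be bounded sequences in $\Delta$. Write $\xi,\xi',\xi''$ for the values of $\xi_s$ at $\gamma_s$, $\gamma_s'$ and $\gamma_s\gamma_s'$, and put $\varrho=|\xi|+|\xi'|+|\xi''|$. Since the two actions commute,
\[ p\cdot\exp\xi''=\gamma_s\gamma_s'p=p\cdot(\exp\xi\exp\xi'). \]
So the claim applies to
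\[ \eta_s=\log\big(\exp\xi\,\exp\xi'\,\exp(-\xi'')\big)=\xi+\xi'-\xi''+O(\varrho^2). \]
As $d\pi$ is injective on $\mf n'$, we obtain $\xi+\xi'-\xi''=o(\varrho)$. This forces $\varrho=O(|\xi|+|\xi'|)$, and so
\begin{equation}\label{eq:additive}
\xi_s(\gamma_s\gamma_s')=\xi_s(\gamma_s)+\xi_s(\gamma_s')+o\big(|\xi_s(\gamma_s)|+|\xi_s(\gamma_s')|\big).
\end{equation}

\smallskip
\emph{Step 3: rescaling.} Let $Q$ be a compact symmetric neighborhood of $e$ which generates $\Delta$, and put $\epsilon_s=\sup_Q|\xi_s|$. If $\epsilon_s=0$, then $\Delta$ fixes $p$. So suppose, after passing to a subsequence, that $\epsilon_s>0$ for all $s$. Choose $\gamma_s\in Q$ with $|\xi_s(\gamma_s)|\ge\frac23\epsilon_s$. We may assume that $\gamma_s$ converges to some $\gamma_*$.

By \eqref{eq:additive}, $\xi_s(\gamma)=O(\epsilon_s)$ for each $\gamma\in\Delta$. Take limits along a nonprincipal ultrafilter. Then $\psi(\gamma)=\lim\xi_s(\gamma)/\epsilon_s$ is a homomorphism $\Delta\to\mf n'$, again by \eqref{eq:additive}. It is bounded on the neighborhood $Q$, hence continuous. By Lemma \ref{lem:T}, $\psi=0$.

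Put $\beta_s=\gamma_*^{-1}\gamma_s$. Since $\psi(\gamma_*)=0$, formula \eqref{eq:additive} gives $\lim|\xi_s(\beta_s)|/\epsilon_s\ge\frac23$, and then $\lim|\xi_s(\beta_s^2)|/\epsilon_s\ge\frac43$. But $\beta_s\to e$, so $\beta_s^2\in Q$ for large $s$. This contradicts the definition of $\epsilon_s$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The semiconjugacy}
By Proposition \ref{prop:fixed}, the orbit $\hG p$ is the graph of a continuous map $\tau:M\to N$. Since $\Delta$ is cocompact, $\tau\to e$ uniformly as $\alpha\to\alpha_{i_0}$. Define
\[ h(z)=\hh\big(\tau(z\Lambda)\,z\big),\qquad z\in\G. \]
This map commutes with $\Lambda$ and tends uniformly to the identity. The induced map of $M$, also called $h$, is homotopic to the identity, hence onto. So $h$ is onto $\G$ as well. The graph of $\tau$ is invariant under \eqref{eq:action}, so Proposition \ref{prop:hol} gives, for all $b\in B$ and $z\in\G$:
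\begin{equation}\label{eq:leaves}
v\mapsto h(vz)\ \text{ is a homeomorphism of $V_b$ onto }\W_b(h(z)).
\end{equation}

Call a map $h':\G\to\G$ \emph{adapted} if $h'(z)\in\hh(Nz)$ and $h'(V_bz)\subset\W_b(h'(z))$ for all $z$ and all $b\in B$. By Proposition \ref{prop:hol}, the value $h'(z)$ determines $h'(vz)$ for $v\in V_b$. These groups generate $\G$, so two adapted maps which agree at one point are equal. The map $h$ is adapted. So is $z\mapsto h(nz)$ for $n\in N$, and so is $f_a\circ h$, by \eqref{eq:cosets}.

For $a\in\mathbb A$, choose $i(a)\in\G$ with $h(i(a))=f_a(h(e))$. The left side lies in $\hh(Ni(a))$ and the right side in $\hh(N)$, so $i(a)\in N$. Also $i(a)\to i_0(a)$ uniformly on $\mathbb A$, because $h$ tends to the identity. Comparing adapted maps at $e$, we get
\begin{equation}\label{eq:semi}
f_a(h(z))=h(i(a)z)\qquad(a\in\mathbb A,\ z\in\G).
\end{equation}

\subsection{Smoothness along the coarse Lyapunov subgroups}
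In this subsection uniform bounds refer to the base point, and may depend on $\alpha$.

\begin{lemma}\label{lem:smoothleaves}
Let $H$ be one of the groups $U_j$ or $W_j$. The sets $h(Hz)$ are uniformly $C^\infty$ immersed submanifolds. They are tangent to a continuous $A$-invariant bundle $E^H$, which tends uniformly to $\mf h=\Lie(H)$ as $\alpha\to\alpha_{i_0}$.
\end{lemma}

\begin{proof}
By \eqref{eq:four} there are $b,b'\in B$ with $\mf h=\mf v_b\cap\mf v_{b'}$. Write $\mf v_b=\mf h\oplus\mf p$ and $\mf v_{b'}=\mf h\oplus\mf p'$, and extend $\mf h\oplus\mf p\oplus\mf p'$ to a decomposition of $\mf g$. In the exponential chart at $h(z)$, the local leaves of $\W_b$ and $\W_{b'}$ are graphs over $\mf v_b$ and $\mf v_{b'}$. They have small slope and uniformly bounded derivatives of each order.

On the first graph, impose only the $\mf p$-component of the equation of the second. By the implicit function theorem, the solutions form a graph $\Sigma$ over $\mf h$, again with small slope and uniformly bounded derivatives. It contains the intersection of the two local leaves, and its tangent space contains $T\W_b\cap T\W_{b'}$.

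By \eqref{eq:leaves}, $u\mapsto h(uz)$ maps a neighborhood of $e$ in $H$ continuously and injectively into that intersection. By invariance of domain the image is open in $\Sigma$. Its tangent space is therefore exactly $E^H=T\W_b\cap T\W_{b'}$. This bundle is invariant and has constant dimension, so it is continuous.
\end{proof}

We quote two further results. The first is a case of the $C^r$ section theorem; see \cite[Theorem 3.7 and Proposition 3.9]{KaSa}. The second is the theorem of Bochner and Montgomery \cite[Chapter V]{MZ}.

\smallskip
\noindent\textbf{(F)} Let a $C^\infty$ diffeomorphism $f$ of a compact manifold contract an invariant foliation $\W$ with uniformly $C^\infty$ leaves. Let $T\W=E_1\oplus E_2$ be a continuous invariant splitting with $\|Df|_{E_1}\|\,\|(Df|_{E_2})^{-1}\|<1$. Then $E_1$ is uniformly $C^\infty$ along the leaves of $\W$.

\smallskip
\noindent\textbf{(BM)} A continuous action of a Lie group on a smooth manifold by $C^\infty$ diffeomorphisms is a $C^\infty$ action.

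\begin{proposition}\label{prop:smooth}
For each $j$, the derivatives of $h$ of all orders along the cosets of $U_j$ exist and are continuous on $\G$.
\end{proposition}

\begin{proof}
Let $Y_z=h(U_jz)$, a smooth manifold by Lemma \ref{lem:smoothleaves}. Let $\phi_z:U_j\to Y_z$ be the homeomorphism $\phi_z(u)=h(uz)$. For $g\in\G$ define
\[ T_{z,g}=\phi_{gz}\circ\phi_z^{-1}:Y_z\to Y_{gz},\qquad h(uz)\mapsto h(ugz). \]
Clearly $T_{z,g'g}=T_{gz,g'}\circ T_{z,g}$.

Let $W$ be $W_j$ or $W_{j+m}$, and take $b\in B$ as in \eqref{eq:fast}. By Lemma \ref{lem:smoothleaves}, $T\W_b=E^W\oplus E^{U_j}$. By \eqref{eq:fast}, this splitting satisfies the hypothesis of (F) for $f_b$, in a suitable norm. So the sets $h(Wvz)$, $v\in V_b$, form a uniformly $C^\infty$ foliation of the leaf $\W_b(h(z))$.

For $w\in W$, the manifolds $Y_z$ and $Y_{wz}$ are transversals to this foliation. Join $e$ to $w$ by a path $w_r$ in $W$. Since $U_j$ normalizes $W$, the path $r\mapsto h(uw_rz)$ stays in the leaf $h(Wuz)$. Thus $T_{z,w}$ is the holonomy of this foliation between the two transversals. It is therefore a $C^\infty$ diffeomorphism. Its derivatives of each order at $h(z)$ are bounded, uniformly for $z\in\G$ and $w$ in a compact set.

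By Lemma \ref{lem:gen}, $W_j$ and $W_{j+m}$ generate $\G$. Hence $T_{z,g}$ is a $C^\infty$ diffeomorphism for \emph{every} $g\in\G$. Take $g=u_0\in U_j$. Then $Y_{u_0z}=Y_z$, and $T_{z,u_0}$ is the map $\phi_z(u)\mapsto\phi_z(uu_0)$. So $U_j$ acts continuously on $Y_z$, on the right, by $C^\infty$ diffeomorphisms. By (BM), the orbit map $\phi_z$ is $C^\infty$.

It remains to prove continuity of the derivatives. Let $z$ range over a compact set which maps onto $M$. By Lemma \ref{lem:words}, $z$ is a product of boundedly many elements from fixed compact subsets of $W_j$ and $W_{j+m}$. Since $\phi_z=T_{e,z}\circ\phi_e$, the derivatives of $\phi_z$ at $e$ of each order are bounded independently of $z$. As $h$ commutes with $\Lambda$, its derivatives along the cosets of $U_j$ are bounded on all of $\G$. Since $h$ is continuous, the Arzel\`a--Ascoli theorem shows that they are continuous.
\end{proof}

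\subsection{End of the proof}
We use the regularity theorem of Katok and Spatzier \cite[Theorem 2.1]{KS94}. Suppose that the iterated brackets of finitely many smooth distributions span the tangent bundle, and that the brackets up to each given length span a bundle of constant rank. Then a function with continuous derivatives of all orders along each distribution is $C^\infty$.

The right invariant distributions $\mf u_j$ satisfy these conditions by Lemma \ref{lem:gen}. Applying the theorem to $\varphi\circ h$ for $\varphi\in C^\infty(M)$, we conclude from Proposition \ref{prop:smooth} that $h$ is $C^\infty$.

Let $J=\det Dh$, a smooth $\Lambda$-invariant function on $\G$. Since $\mf g$ is perfect, $\det\Ad=1$. Differentiating \eqref{eq:semi} therefore gives
\[ J(i(b)z)=\det Df_b(h(z))\,J(z)\qquad(b\in B). \]
For small perturbations $\det Df_b\ge\lambda^{1/2}$, because $\det Df_b\to1$. Also, $i(b)\in N$ is close to $i_0(b)$, so $d(i(b)^tvz,i(b)^tz)=O(\lambda^t)$ for $v\in V_b$.

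Suppose $J(z)=0$. Then $J(i(b)^tz)=0$ for all $t\geq0$. Since $J$ is Lipschitz,
\[ \lambda^{t/2}|J(vz)|\le|J(i(b)^tvz)|=O(\lambda^t), \]
and so $J(vz)=0$. The zero set of $J$ is thus invariant under every $V_b$, hence under $\G$. It is not all of $\G$, by Sard's theorem, because $h$ is onto. So it is empty.

Thus $h:M\to M$ is a covering map homotopic to the identity, and hence a diffeomorphism. Its lift to $\G$ is then a diffeomorphism too. By \eqref{eq:semi}, $h^{-1}f_ah$ is left translation by an element $i(a)$ of $N$ for $a\in\mathbb A$, and therefore for all $a\in A$. The map $i(a)=h^{-1}f_ah(e)$ is a continuous homomorphism $A\to N$, and $\alpha(a)\circ h=h\circ\alpha_i(a)$. We have already seen that $h$ tends to the identity and $i$ to $i_0$. This proves Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{Ar} R. Arens, \emph{Topologies for homeomorphism groups}, Amer. J. Math. \textbf{68} (1946), 593--610.

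\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{Ch} C. Chevalley, \emph{Theory of Lie Groups I}, Princeton University Press, 1946.

\bibitem{DK} D. Damjanovi\'c and A. Katok, \emph{Local rigidity of partially hyperbolic actions. II: The geometric method and restrictions of Weyl chamber flows on $SL(n,\R)/\Gamma$}, Int. Math. Res. Not. (2011), 4405--4430.

\bibitem{DSVX} D. Damjanovi\'c, R. Spatzier, K. Vinhage and D. Xu, \emph{The Zimmer program for partially hyperbolic actions}, arXiv:2211.08195.

\bibitem{De} V. Deodhar, \emph{On central extensions of rational points of algebraic groups}, Amer. J. Math. \textbf{100} (1978), 303--386.

\bibitem{FKS} D. Fisher, B. Kalinin and R. Spatzier, \emph{Totally nonsymplectic Anosov actions on tori and nilmanifolds}, Geom. Topol. \textbf{15} (2011), 191--216.

\bibitem{GP} A. Gleason and R. Palais, \emph{On a class of transformation groups}, Amer. J. Math. \textbf{79} (1957), 631--648.

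\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KaSa} B. Kalinin and V. Sadovskaya, \emph{On the classification of resonance-free Anosov $\Z^k$ actions}, Michigan Math. J. \textbf{55} (2007), 651--670; arXiv:math/0608562.

\bibitem{KS94} A. Katok and R. Spatzier, \emph{Subelliptic estimates of polynomial differential operators and applications to rigidity of abelian actions}, Math. Res. Lett. \textbf{1} (1994), 193--202.

\bibitem{KS97} A. Katok and R. Spatzier, \emph{Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. \textbf{216} (1997), 287--314.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological Transformation Groups}, Interscience, 1955.

\bibitem{PSW} C. Pugh, M. Shub and A. Wilkinson, \emph{H\"older foliations, revisited}, J. Mod. Dyn. \textbf{6} (2012), 79--120.

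\bibitem{SV} R. Spatzier and K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. \textbf{37} (2024); arXiv:1901.06559.

\bibitem{Th} W. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology \textbf{13} (1974), 347--352.

\bibitem{V} K. Vinhage, \emph{On the rigidity of Weyl chamber flows and Schur multipliers as topological groups}, J. Mod. Dyn. \textbf{9} (2015), 25--49.

\bibitem{VW} K. Vinhage and Z. J. Wang, \emph{Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method}, Geom. Dedicata \textbf{200} (2019), 385--439. Numbering refers to arXiv:1510.00848.

\bibitem{ZJW} Z. J. Wang, \emph{Local rigidity of higher rank partially hyperbolic algebraic actions}, arXiv:1103.3077.

\bibitem{ZWW1} Z. W. Wang, \emph{Local centralizer rigidity near elements of the Weyl chamber flow}, arXiv:2309.07282.

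\bibitem{ZWW2} Z. W. Wang, \emph{Local centralizer rigidity for twisted Weyl chamber flows}, arXiv:2606.09075.

\bibitem{WW} Z. W. Wang and A. Wilkinson, \emph{Local centralizer rigidity for a non-generic diagonal map}, arXiv:2609.04643.

\bibitem{We} C. Weibel, \emph{An Introduction to Homological Algebra}, Cambridge University Press, 1994.

\end{thebibliography}

\end{document}
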